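# An exotic affine three-space with trivial Makar-Limanov invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth contractible complex affine threefold which has a trivial Makar-Limanov invariant but is not isomorphic to $\mathbb A^3$. It is obtained from two one-parameter families of Danielewski surfaces. We show that every additive group action on it preserves a pencil of Danielewski surfaces of degree at least five.

## Introduction

The Russell cubic $x+x^2y+z^2+t^3=0$ in $\mathbb C^4$ is a smooth contractible threefold. Makar-Limanov [ML96] proved that it is *exotic*, that is, not isomorphic to $\mathbb A^3$, by showing that $x$ is invariant under every $\mathbb G_a$-action. The ring $\mathrm{ML}(X)$ of functions invariant under all such actions has since been the main tool for recognizing exotic affine spaces [KML97].

A smooth contractible affine surface with $\mathrm{ML}=\mathbb C$ is the plane [MS80]. It is natural to ask whether $\mathbb A^3$ is characterized in the same way. As far as we know, every exotic threefold described so far has a nontrivial invariant (see [Zai00]), and so do the recent counterexamples to cancellation in higher dimensions [Ope26], [ADWW26]. The cylinder over the Russell cubic has a trivial invariant [Dub09] and is even flexible [Pol26], but it is not known to be exotic. The question becomes true for a variant of the invariant which uses only actions with a slice [DG21].

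We answer it in the negative. Dubouloz [Dub05] showed that a Danielewski-Fieseler surface over the affine line has a trivial invariant exactly when the tree of its degenerate fiber is a comb. The following threefolds are $\mathbb A^1$-fibered over the plane, with a comb of height one over the generic point of each coordinate axis.

**Definition 0.1.** For irreducible polynomials $P\in\mathbb C[F,R]$ and $Q\in\mathbb C[G,R]$, monic in $R$, we let
$$B(P,Q)=\mathbb C[F^{\pm1},G,R,P/G]\ \cap\ \mathbb C[F,G^{\pm1},R,Q/F].$$

**Theorem 0.2.** *Let $\Phi=R^2-F$ and*
$$P=\Phi^7+FR^3\Phi^3-F^2R^5,\qquad Q=R^5-G .$$
*Then $X=\operatorname{Spec}B(P,Q)$ is a smooth contractible affine threefold with $\mathrm{ML}(X)=\mathbb C$, and the group generated by its $\mathbb G_a$-actions has an open orbit. It is not isomorphic to $\mathbb A^3$.*

The last assertion follows from a description of all actions on $X$.

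**Theorem 0.3.** *Every $\mathbb G_a$-action on $X$ leaves invariant a regular function whose general fibers are Danielewski surfaces $xy=p(z)$, where $p$ has simple roots and degree at least $5$.*

We do not decide whether $X$ is flexible in the sense of [AFKKZ13], nor whether some cylinder over $X$ is an affine space.

Section 1 contains preliminaries. In section 2 we prove that $X$ is smooth and contractible. In section 3 we describe the other presentations of $X$ of the form 0.1. Sections 4 and 5 prove Theorem 0.3 by choosing a presentation which is minimal with respect to a given action.

The passage from one presentation to another is Freudenburg's local slice construction [Fre97], in the form given by Daigle [Dai04]. Over $\mathbb C[[R]]$ these constructions resemble rank two cluster mutations, as in the extractions of curves studied by Ducat [Duc16]. The idea behind the example is that they simplify $X$ once $P$ splits into its branches, but not globally. The degree estimates rest on the Shestakov-Umirbaev inequality [SU04], [Kur08]. The descent follows the pattern of the Noether-Fano method, and Proposition 3.4 is in the spirit of Sathaye's theorem [Sat83].

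## 1. Preliminaries on rulings and degree functions

### Rulings of Danielewski surfaces

**Definition 1.1.** Let $k$ be a field of characteristic zero. A *frame* of the algebra $k[G,R,G^*]/(GG^*-p(R))$ is a triple obtained from $(G,R,G^*)$ by a sequence of the following moves, which preserve the relation:

- exchanging $G$ and $G^*$;
- replacing $(G,G^*)$ by $(cG,c^{-1}G^*)$, with $c\in k^*$;
- a *shift* $R\mapsto R+G\psi(G)$, with $G$ fixed.

The first term of a frame is called a *ruling*.

By [ML90] and [Dai03], the kernel of every nonzero locally nilpotent derivation is $k[G']$ for a ruling $G'$. Up to a scalar, a ruling not proportional to $G_0=G$ is the last term of a chain
$$G_iG_{i+1}=p(R_i),\qquad R_0\in R+Gk[G],\qquad 0\ne R_i-R_{i-1}\in G_ik[G_i].$$

We let $S_m$ be the complex surface $GG^*=R^m$. On a polynomial curve $\mathbb A^1\to S_m$, the *type* of a ruling $G$ is the pair $(n,b)$, where $n=\deg G$ and $b$ is the least degree of a shift of $R$.

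**Lemma 1.2.** *Let $m\ge5$.*

*a) On a component of a fiber of a ruling of $S_m$, every ruling has degree $0$, $1$, or at least $m-1$.*

*b) Suppose that $G$ has type $(n,b)$ on a polynomial curve, with $0<b<n$ and $mb>2n$. The type $(n',b')$ of a ruling not proportional to $G$ either equals $(mb-n,b)$ or satisfies $b'\ge n$ and $n'\ge(m-1)b'$. In both cases $n'\ge mb-n>n$ and $mb'<2n'$.*

*Proof.* If $\deg R_{i-1}<\deg G_i$, then $\deg R_i\ge\deg G_i$, and
$$\deg G_{i+1}=m\deg R_i-\deg G_i\ge(m-1)\deg R_i>\deg R_i .$$
So this situation propagates along a chain. In (a), it holds at $i=1$, with $\deg G_1=m$ on a fiber $G_0=c\neq0$ and $\deg G_1=1$ on $G_0=0$. In (b), take $R$ of degree $b$. If $R_0=R$, then $G_1$ has type $(mb-n,b)$ and it holds at $i=1$. Otherwise it holds at $i=0$, with $R_{-1}=R$. ∎

### Degree functions

**1.3.** Let $\operatorname{Spec}B$ be a smooth affine threefold with constant units and a nowhere vanishing $3$-form $\omega$. Let $E\neq0$ be a locally nilpotent derivation of $B$, and $k=\operatorname{Frac}(\ker E)$. Then $B\otimes_{\ker E}k=k[\tau]$, and we let $\delta=\deg_\tau$. It is nonnegative on $B\setminus\{0\}$ and vanishes there exactly on $\ker E$. A bar denotes the leading term with respect to $\delta$.

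We extend $\delta$ to rational differential forms by giving degree $1$ to $d\tau$ and degree $0$ to the differentials of a transcendence basis of $k$. Then $\delta(dh)\le\delta h$ and $\delta(\alpha\wedge\alpha')\le\delta\alpha+\delta\alpha'$. Since $\omega$ is invariant, $\delta\omega=1$. For algebraically independent $t_1,\dots,t_p$ and $h\in\mathbb C(t_1,\dots,t_p)$, it follows that
$$\delta(\partial h/\partial t_p)\le\delta h+\delta(dt_1\wedge\dots\wedge dt_{p-1})-\delta(dt_1\wedge\dots\wedge dt_p).\tag{1}$$

Let $t_1,\dots,t_p$ be algebraically independent over a subfield $L_0$. For a Laurent polynomial $\beta=\sum c_It^I$ over $L_0$, put $w(\beta)=\max(\delta c_I+I\cdot\delta t)$. Its *top form* is the sum of the terms $\bar c_IT^I$ attaining this maximum.

**Lemma 1.4.** *Suppose that $\delta(\partial h/\partial t_i)\le\delta h-\delta t_i+\Theta$ for all $i$ and all $h\in L_0(t_1,\dots,t_p)$.*

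*a) If the top form of $\beta$ vanishes to order $k$ at $\bar t$, then $\delta\beta\ge w(\beta)-k\Theta$.*

*b) If $p=1$ and $\alpha$ is algebraic over $L_0$, then $\delta(t-\alpha)\ge\delta t-\Theta$ for every extension of $\delta$.*

*Proof.* For (a), choose $|I|=k$ such that the corresponding derivative of the top form does not vanish at $\bar t$. Then $w(\beta)-I\cdot\delta t=\delta(\partial^I\beta)\le\delta\beta-I\cdot\delta t+k\Theta$.

For (b), let $h$ be the minimal polynomial of $\alpha$. Then $\alpha-t$ is a root of $\sum_j\frac{h^{(j)}(t)}{j!\,h(t)}T^j$. The constant term is $1$, and the $j$-th coefficient has degree at most $-j(\delta t-\Theta)$. ∎

The lemma also applies when $\delta$ is the opposite of any valuation trivial on $\mathbb C$.

## 2. The threefold $X$ as an affine modification

**2.1.** For $B=B(P,Q)$ we put
$$G^*=P/G,\quad F^*=Q/F,\quad V_P=\mathbb C[F,G,R,G^*],\quad V_Q=\mathbb C[F,G,R,F^*].$$
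Let $\nu_F$ be the $(F,Q)$-adic order and $\nu_G$ the $(G,P)$-adic order. Then
$$B=\{h\in V_P[1/F]:\nu_F(h)\ge0\}=\{h\in V_Q[1/G]:\nu_G(h)\ge0\}.$$
Hence $B$ is normal, $F$ and $G$ are prime in $B$, and the units are constant. The form
$$\omega=\frac{dF\wedge dG\wedge dR}{FG}$$
has neither zeros nor poles. We denote by $Z_P$ and $Z_Q$ the plane curves $P=0$ and $Q=0$.

**2.2.** From now on $B$ is the ring of Theorem 0.2. Put $y=F/R$ and $q=R-y$. Then $P=R^7(q^7+yq^3-y^2)$, and $Z_P$ is parametrized by $q=v(v-1)$, $y=vq^3$. Thus
$$R=v(v-1)\pi(v),\qquad F=v^5(v-1)^4\pi(v),\qquad \pi=1+v^3(v-1)^2 .$$
The polynomial $R(v)$ has seven simple roots. The curve $Z_P$ meets the axes only at the origin. Outside the origin the parametrization is an isomorphism, with inverse $v=y/q^3$.

Over $\Lambda=\mathbb C[[R]]$ we therefore have $P=-\prod_{i=1}^7(F-\varphi_i)$, where the $\varphi_i$ have orders $5,4,1,1,1,1,1$. The last five have distinct leading coefficients: these are the values of $y=-q$ at the roots of $\pi$, and they determine $v$.

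### Smoothness

**Proposition 2.3.** *$X$ is a smooth affine threefold, and $\{F=G=0\}$ is a disjoint union of seven affine lines.*

*Proof.* We have $V_Q=\mathbb C[F,F^*,R]$ and $G=R^5-FF^*$. Over $R\neq0$, $X$ is the affine modification [KZ99] of this space along the smooth divisor $G=0$, with center the smooth curve $Z_P\setminus\{0\}$. By faithfully flat descent it remains to study $B\otimes_{\mathbb C[R]}\Lambda$.

Let $U\ne0$ be a nonunit of $\Lambda$, and let $\varphi=(\varphi_i)$ be a family of distinct nonunits dividing $U$. Define $B(\varphi;U)$ by the formula of 0.1 over $\Lambda$, with $P=\prod(F-\varphi_i)$ and $Q=U-G$. Put $r=Q/F$ and $\psi_i=U/\varphi_i$. Then $B(\varphi;U)$ is the subring of $\Lambda[F,r][1/G]$ on which the orders along the sections $(F,r)=(\varphi_i,\psi_i)$ are nonnegative.

Call $(\varphi;U)$ *good* if this ring is a smooth $\Lambda$-algebra and $\{R=F=0\}$ is a disjoint union of affine lines, one for each $\varphi_i$. We make three observations.

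(a) *A single $\varphi_1$ with $\psi_1$ a unit is good.* With $t=(r-\psi_1)/G$, the ring is $\Lambda[F,G,t]/(F(\psi_1+Gt)+G-U)$.

(b) *Suppose that $\varphi$ is the union of two good families, and that $\psi_i-\psi_j$ is a unit whenever $i$ and $j$ lie in different families. Then $\varphi$ is good.* The products $e_1,e_2$ of the $r-\psi_i$ over the two families generate the unit ideal. Inverting $e_1$ removes the conditions imposed by the first family, and similarly for $e_2$. The lines of the $l$-th family lie in $e_l=0$, because $e_l/G$ is regular on the corresponding spectrum.

(c) *If $U'=P(0)/U$ is a nonunit of $\Lambda$ divisible by all $\varphi_i$, then $B(\varphi;U)\simeq B(\varphi;U')$ over $\Lambda[F]$.* Exchange $G$ and $G^*$. This preserves $V_P$, and the ideals $(F,G-U)$ and $(F,G^*-U')$ agree at their generic point.

Start with $U=R^5$. By (a) and (b) we may remove the root of order $5$. By (c) we then replace $U$ by an element of order $9-5=4$, and remove the root of order $4$. By (c) again, $U$ acquires order $5-4=1$. Now the five $\psi_i$ are units with distinct residues, so (a) and (b) finish the proof. On $X$ the sets $\{F=G=0\}$ and $\{R=F=0\}$ coincide, since $G=R^5-FF^*$. ∎

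### Topology and additive group actions

**Proposition 2.4.** *$X$ is contractible.*

*Proof.* Removing the seven lines changes neither $\pi_1$ nor $H_2$. What remains is the union of $W=\{FG\ne0\}\simeq(\mathbb C^*)^2\times\mathbb C$ and two disjoint smooth connected divisors
$$D_F\simeq\mathbb C^*\times\mathbb C,\qquad D_G\simeq(Z_P\setminus\{0\})\times\mathbb C .$$
Their meridians form a basis of $\pi_1(W)$, so $X$ is simply connected. The Gysin sequence shows that $H_2(X)$ is the cokernel of $H_1(D_F)\oplus H_1(D_G)\to H_2(W)=\mathbb Z$. A small loop around a root of $\pi$, where $F$ has a simple zero, maps to a generator. Hence $H_2(X)=0$.

The Euler characteristic of $X$ is $0+0+(1-7)+7=1$. Since $X$ is a smooth affine threefold, $H_3(X)$ is free and the higher groups vanish. So $X$ is acyclic, hence contractible. ∎

**Proposition 2.5.** *$\mathrm{ML}(X)=\mathbb C$, and the group generated by the $\mathbb G_a$-actions has an open orbit.*

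*Proof.* A $\mathbb C[F]$-derivation of $V_P$ lowers $\nu_F$ by at most one, so its product with $F$ preserves $B$. Applying this to $G\partial_R$ and $G^*\partial_R+P_R\partial_G$ gives locally nilpotent derivations of $B$ with fields of invariants $\mathbb C(F,G)$ and $\mathbb C(F,G^*)$. Symmetrically, there is one with field $\mathbb C(F^*,G)$. These three fields intersect in $\mathbb C$, and the three vector fields are generically independent. ∎

## 3. Charts and pencils

### Admissible charts

**Definition 3.1.** A *chart* is a triple $(F,G,R)$ in $B$ for which $B=B(P,Q)$, where $Z_P$ and $Z_Q$ are polynomial curves, $P(0,R)=R^m$ and $Q(0,R)=R^n$.

**3.2.** Consider pairs of polynomial curves $(Z_P,Z_Q)$, up to scalings of the coordinates and shifts of $R$, where $F$ has degree $m$ on $Z_P$ and $G$ has degree $n$ on $Z_Q$. We require that $G$ divides $R^m$ on $Z_Q$ and that $F$ divides $R^n$ on $Z_P$. Thus $Z_Q$ lies in $S_m$ and $Z_P$ lies in $S_n$. Let $(n,b)$ and $(m,a)$ be the types of $G$ and $F$ on them.

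An *$F$-move* replaces the frame of $S_m$ by another one, which changes $Z_Q$ and keeps $Z_P$. A pair is *$F$-minimal* if $mb>2n$. We define $G$-moves and $G$-minimality ($na>2m$) symmetrically.

The *initial pair*, that of Theorem 0.2, has $(m,a;n,b)=(14,7;5,1)$ and is minimal in both senses. A pair is *admissible* if it is obtained from the initial pair by a sequence of moves, each applied to a pair which is minimal for that move. Such a move does not decrease $m$ or $n$, so it preserves the divisibility conditions.

A chart is *admissible* if its pair is, possibly after exchanging $F$ and $G$. We name the coordinates so that the next lemma holds as written.

**Lemma 3.3.** *Admissible pairs are stable under all moves. They satisfy:*

*1) either $Z_P$ is the initial curve, or $m\ge3a\ge21$;*

*2) either $(n,b)=(5,1)$, or $n\ge\max(9,5b)$;*

*3) unless the pair is initial, $na<2m$ or $mb<2n$.*

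*Proof.* By Lemma 1.2(b), a nontrivial $F$-move from an $F$-minimal pair preserves (2) and gives $mb<2n$. Since $ab\ge7$, the new pair is $G$-minimal. Similarly, a nontrivial $G$-move from a $G$-minimal pair preserves (1) and gives $na<2m$, so the new pair is $F$-minimal.

Thus every admissible pair is obtained by an $F$-move from an $F$-minimal admissible pair, and likewise for $G$. A composite of $F$-moves is an $F$-move, so stability follows. ∎

In particular, every ruling of $S_m$ has degree at least $5$ on $Z_Q$. The rest of this section, and 4.1 to 4.6, use only the inequalities
$$m,n\ge5,\qquad \tfrac1n+\tfrac2m\le\tfrac12 .$$
These remain true when $F$ and $G$ are exchanged.

### The rulings of a pencil

Fix an admissible chart and let $K=\mathbb C(F)$. Then $B\otimes_{\mathbb C[F]}K$ is the Danielewski algebra $GG^*=P(R)$ over $K$. Its rulings are the *rulings of the pencil $F$*. We normalize them to lie in $V_P$ and to be divisible by no $F-c$.

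**Proposition 3.4.** *Let $G'$ be a ruling of the pencil $F$. There are a frame $(G',R')$ and a polynomial $\lambda\in\mathbb C[F]$ such that $R^\flat=\lambda R'$ lies in $V_P$ and:*

*1) $G'$ is nonconstant on every fiber of $F$ in $X$, and $dF\wedge dG'\wedge dR^\flat$ is a constant multiple of $F\lambda G'\omega$;*

*2) on the fiber over a root $c$ of $F\lambda$, the function $R^\flat$ is algebraic over $\mathbb C(G')$, of degree $n_c\ge4$;*

*3) if $\lambda$ is constant, then $(F,G',R')$ is an admissible chart, and $n_0$ is the degree of $G'$ on $Z_Q$.*

*Proof.* We first show that $G'$ is nonconstant on each fiber $S=\{F=c\}$ of $V_P$. Extend scalars to a complete discrete valuation ring at $c$ over which $P$ splits, and choose a root $\alpha$. On the generic fiber, each move of 1.1 changes the class of the line $L=\{G=0,R=\alpha\}$ at most by a sign. So $L\pm L'=\operatorname{div}h$ for a line $L'$ in $G'=0$, and we normalize $h$ to have order zero along $S$.

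If $G'$ were constant on $S$, the closure of $L'$ would miss $S$. Then $h|_S$ would generate the ideal $(G,R-\alpha)$ of $\mathcal O(S)$. It would divide $G$, hence be a scalar multiple of $G$, because $\mathbb C[G]$ is factorially closed. This is absurd since $m\ge2$.

A locally nilpotent derivation with invariants $F,G'$, once divided by the largest possible power of $F-c$, induces a nonzero one on $S$. For $c=0$ it follows that $G'|_S$ is a polynomial in a ruling of $S_m$, and so is nonconstant on $Z_Q$. The moves preserve $dF\wedge dG\wedge dR/G$ up to sign, and (1) follows.

The derivation $G'\partial/\partial R'$ is regular on $V_P$. Hence the $\lambda\in K$ with $\lambda R'\in V_P+K[G']$ form an ideal of $\mathbb C[F]$; let $\lambda$ generate it. After a shift we have $\lambda R'+\mu\in V_P$ with $\mu\in K$. Now $R'$ is integral over $\mathbb C[F]$ on $G'=0$, and this divisor meets every fiber, since the fibers have constant units. So $\mu\in\mathbb C[F]$, and $R^\flat\in V_P$. Put
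$$P^\flat=\lambda^mP(F,R^\flat/\lambda),\qquad V^\flat=\mathbb C[F,G',R^\flat,P^\flat/G']\subset V_P .$$

Suppose that $\lambda(c)\ne0$. Then $G'$ and $R^\flat$ are algebraically independent on $S$, so the two rings agree after localizing at $F-c$. For $c=0$, we obtain a frame of $S_m$, up to scalars, in which $G'$ has degree at least $5$ on $Z_Q$. This proves (2) in this case. If $\lambda$ is constant, then $V^\flat=V_P$. By 2.1, $B=B(P,Q')$, where $Q'$ is the equation of $Z_Q$ in the new frame. This proves (3).

Suppose that $\lambda(c)=0$. The fiber of $V^\flat$ is $S_m$, and $S$ maps onto a dense subset of a curve $\Gamma\subset S_m$. The degree of $G'$ on $\Gamma$ is $n_c$. By the choice of $\lambda$, $R^\flat$ is not a polynomial in $G'$ on $\Gamma$.

At least one of $G,G^*$ does not lie in the localization of $V^\flat$ at $F-c$; otherwise $R$ would too, by normality. Clearing its denominator and reducing modulo $F-c$, we obtain a nonzero function on $S_m$ which vanishes on $\Gamma$ and is killed by a nonzero locally nilpotent derivation. So $\Gamma$ is a component of a fiber of a ruling. It is a line, so $n_c\neq1$, and Lemma 1.2(a) gives $n_c\ge m-1\geq4$. ∎

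## 4. Rulings of minimal degree

Let $E$ and $\delta$ be as in 1.3. Consider the pencil $F$ of an admissible chart, and assume that $\delta F>0$.

**4.1.** Fix a ruling, and write $G,R$ for the functions $G',R^\flat$ of Proposition 3.4. Let $d=\deg(F\lambda)$, and let $d_c$ be the multiplicity of a root $c$ of $F\lambda$. Put
$$g=\frac{\delta G}{m},\qquad f=\begin{cases}\delta F/n_0&\text{if }d=1,\\0&\text{if }d\ge2,\end{cases}\qquad \kappa=\sum_c\frac{d_c}{n_c}.$$
Since $n_c\ge4$, we have
$$\kappa\,\delta F-\tfrac12(d-1)\delta F\le f.\tag{2}$$

A *slice* is an element of $B\cap(K^*R+K[G])$. By 3.4, it has the form $y=\mu R+\mu'$, with $\mu\in\mathbb C[F]$ and $\mu'\in\mathbb C[F,G]$. Let $P_y\in\mathbb C[F][y]$ be its minimal polynomial on $G=0$, which is monic of degree $m$. Then $P_y/G$ is the product of a ruling and a polynomial in $F$.

Since $F\notin\ker E$, there is $\xi\in\ker E$ outside $K[G]$. Given a slice $y$, write $\beta=uG^j\xi\in\mathbb C[F,G,y]$, where $j\ge0$ is minimal, $u\in K^*$, and no $F-c$ divides $\beta$. The degree $N\geq1$ of $\beta$ in $y$ does not depend on $y$. Since $P_y^j$ divides $\beta(F,0,y)$, we have $mj\le N$.

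Let $\nu_c$ be the order along $F=c$. Since $\xi\in B$ and $\delta\xi=0$,
$$\delta\beta=j\,\delta G+\delta u\le j\,\delta G+\delta F\sum_c\nu_c(\beta).\tag{3}$$
Let $k_c(t)$ be the number of roots $\alpha$ of $\beta$, as a polynomial in $y$, with $\nu_c(y-\alpha)>t$. By Gauss's lemma,
$$\nu_c(\beta)=\int_0^\infty k_c(t)\,dt,$$
and $k_c(0)$ is the multiplicity in $\beta|_{F=c}$ of the relation between $G$ and $y$ on that fiber. Applying this to $R$ gives $k_c(t)\le N/n_c$ for $t\ge\nu_c(\mu)$. Lemma 1.4(b) gives $k_c(t)=0$ for $t\ge\nu_c(\mu)+d_c$.

### Slices of small degree

**Lemma 4.2.** *Let $\epsilon=\delta F+\delta G-\delta(dF\wedge dG)\ge0$. Then $\epsilon<2(f+g)$. If $\delta G>0$ and $\gamma=(f+g)/\delta G\le1/3$, there is a slice $y$ for which $\beta$ has total degree at most $(1+\gamma)N$ in $(G,y)$.*

*Proof.* Take $y=R$. Let $\beta_N$ be the leading coefficient of $\beta$, and $\alpha_i$ its roots. For a general $T\in\mathbb C$, consider the resultant
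$$\vartheta=\beta_N^{2N}\prod_{i,l}(\alpha_i-\alpha_l+T)\in\mathbb C[F,G]\setminus\{0\}.$$
By (1) and Lemma 1.4(b), $\delta(R-\alpha_i)\ge\rho:=(d-1)\delta F+\epsilon+1$. Hence
$$\delta(\alpha_i-\alpha_l+T)\le\delta(R-\alpha_i)+\delta(R-\alpha_l)-\rho .$$
By (3), $\delta\beta\le N(g+\kappa\,\delta F)$. With (2), this gives
$$0\le\delta\vartheta\le2N\delta\beta-N^2\rho<N^2\bigl(2(f+g)-\epsilon\bigr).$$
This proves the first claim. Differentiating in $G$ and using (1) gives $\delta\vartheta\ge(\delta G-\epsilon)\deg_G\vartheta$. So $\deg_G\vartheta\le2\gamma N^2$.

Now regard the $\alpha_i$ as algebraic over $K((1/G))$. Let $e_0=\deg_G\beta_N$, and let $\Sigma(t)$ be the proportion of pairs with $\deg_G(\alpha_i-\alpha_l)>t$. The last inequality says that
$$\int_0^\infty\Sigma\le I:=2\gamma-2e_0/N .$$
Let $t_0\geq1$ be least such that some class of the equivalence relation $\deg_G(\alpha_i-\alpha_l)\le t_0$ contains more than half of the roots. This class is Galois stable, so the polynomial part $\psi$ of its barycenter lies in $K[G]$.

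Let $\sigma(t)$ be the proportion of roots with $\deg_G(\alpha_i-\psi)\le t$. For $t\geq t_0$ we have $\Sigma\ge2\sigma(1-\sigma)$. The total degree of $\beta$ in $(G,R-\psi)$ is at most
$$e_0+N\Bigl(t_0+\int_{t_0}^\infty(1-\sigma)\Bigr).$$
If $t_0>1$, then $\Sigma\ge1/2$ on $[0,t_0)$. So $t_0\le2I$ and the integral is at most $I-t_0/2$, which gives the bound $4\gamma N\le(1+\gamma)N$. If $t_0=1$, the integral is at most $I/2\sigma(1)-(1-\sigma(1))\le I/2$, which gives $(1+\gamma)N$. We take for $y$ a multiple of $R-\psi$. ∎

**4.3.** Given $z\in K^*y+K[G]$, let $Z\subset\mathbb C^2$ be the slice $F=1$ of the variety of homogeneous relations between $\bar F,\bar G,\bar z$. It is stable under a finite diagonal group, which acts transitively on its components. So $Z$ lies in a line only if $\bar G$ is a Laurent monomial in $\bar F$, or $\bar z$ is a linear polynomial in $\bar G$ with such coefficients. The order $k$ of Lemma 1.4(a) is at most the multiplicity of the top form at any point of $Z$.

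**Lemma 4.4.** *Suppose that $Z$ lies in no line. Let $h\ne0$ have total degree at most $D$, degree at most $D'$ in one of the two variables, and multiplicity at least $k$ along $Z$. Then $k\le\max(D/2,(D+D')/3)$.*

*Proof.* Let $D'$ refer to the second variable. If the first takes at least three values on $Z$, choose three noncollinear points with distinct first coordinates. They lie on a parabola $\Pi$ which is a graph over the first variable. Write $h=\Pi^lh'$ with $h'$ prime to $\Pi$. Restricting $h'$ to $\Pi$ gives $3(k-l)\le(D-2l)+(D'-l)$.

Otherwise $Z$ lies on two vertical lines, with at least two points on each. The same argument with these lines gives $2k\le D$. ∎

**Proposition 4.5.** *Suppose that $\gamma\le1/4$, or that $\gamma\le19/70$ and $\delta F\ge\delta G/2$. Choose $y$ as in 4.2, of minimal degree among the slices in $K^*y+KG+K$. Then $x=\delta y/\delta G$ satisfies either $x\le1/2$, or*
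$$\gamma>1/4,\qquad x<1,\qquad x(2-x)<3\gamma .$$

*Proof.* Let $G_1\in G+\mathbb C[F]$ have minimal degree $s=\delta G-\epsilon_1$. Then $s\ge\delta G-\epsilon>0$, and $\bar G_1$ is not a monomial in $\bar F$. Put $\ell=\delta y$ and $x_1=\ell/s\geq x$. We may assume that $x>1/2$.

Let $\Delta=w(\beta)$, computed in the variables $F,G_1,y$. Then $N\le\Delta/\ell$ and $j\,\delta G\le\Delta g/\ell$. The total degree of $\beta$ in $(G_1,y)$ is at most
$$D=\frac{\Delta}{\ell}\max\bigl(1,\min(x_1,1+\gamma)\bigr).$$
Put $\chi=(1+\min(x_1,1+\gamma))/3\geq1/2$, so that $D/2\le\chi\Delta/\ell$.

For each $c$, let $h_c$ be maximal such that $y$ is congruent modulo $(F-c)^{h_c}$ to an element of $\mathbb C[F]G_1+\mathbb C[F]$. Let $z\in y+KG_1+K$ have minimal degree $\ell-\eta$. Put
$$U=\eta+\delta F\sum h_c .$$

*If $U>0$, then $s-\ell\ge\max(U,\delta F)$.* By the Chinese remainder theorem, there is a slice $y_1=z/q+\phi G_1+\phi_0$, with $q=\prod(F-c)^{h_c}$ and $\phi,\phi_0\in K$. Let $l$ be maximal with $l\,\delta F<U$. By linear algebra, there is a nonzero $q'\in\mathbb C[F]$ of degree at most $l$ such that the fractional part of $q'\phi$ has degree at most $-l-1$. Subtracting polynomial parts from $q'y_1$ gives a slice of degree at most
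$$\max\bigl(l\,\delta F+\ell-U,\ s-(l+1)\delta F\bigr).$$
The first term is less than $\ell$, so the claim follows from the minimality of $y$.

We now bound the multiplicities. By minimality, $y$ is not constant on a fiber, and $\bar y$ is not a monomial in $\bar F$. So all the linear relations counted by $U$ involve $G_1$, and they have multiplicity at most
$$k_1=\Delta/\max(\ell,s).$$
Thus $k_c(t)\le k_1$ for $t<h_c$. For $t\ge h_c$, the relevant relation has total degree at least $2$, so $k_c(t)\le D/2$.

Passing from $y$ to $z$ lowers $w(\beta)$ by at most $\eta k_1$. The new top form has degree at most $k_1$ in one variable; if $\eta>0$, this variable is $z$. By 4.3 and Lemma 4.4, its order of vanishing is at most $\chi\Delta/\ell$. We apply Lemma 1.4(a) to $F,G_1,z$, with
$$\Theta=\ell-\eta-\epsilon_1-\delta\mu-(d-1)\delta F-1,$$
and compare with (3). Using (2), we obtain
$$\ell-g<U\min(x_1,1)+\chi(\ell-U)-\epsilon_1/2+f .$$
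Since $f+g-\epsilon_1/2\le\gamma s$, it follows that
$$\gamma>x_1(1-\chi)-(U/s)\bigl(\min(x_1,1)-\chi\bigr).$$

If $U>0$, then $U/s\le1-x_1$, and the right side is at least $(x_1^2-x_1+1)/3\ge1/4$. Moreover $\delta F\le s-\ell<\delta G/2$. This contradicts the hypothesis, so $U=0$.

For $x_1\ge1$, the right side is then at least $(1-\gamma^2)/3>\gamma$. Hence $1/2<x\le x_1<1$ and $3\gamma>x_1(2-x_1)\geq x(2-x)>3/4$. ∎

**Proposition 4.6.** *Suppose that $G$ has minimal degree among the rulings of the pencil, and that the slice $y=\mu R+\mu'$ of 4.5 satisfies $\delta y\le\delta G/2$. Then $d=1$ and $\mu$ is constant.*

*Proof.* Let $\ell=\delta y$, and compute $\Delta=w(\beta)$ in $F,G,y$. By minimality $w(P_y)\ge\delta P_y\ge2\delta G$, so
$$j\,\delta G\le\Delta\min(1/2,\ g/\ell).$$
For $t<\nu_c(\mu)$ we have $k_c(t)\le\deg_G\beta\le\Delta/\delta G$.

The set $Z$ has two points with different $y$-coordinates. The equation of the line through them involves $G$. If it divides the top form exactly $l$ times, restriction to it gives $2(k-l)\le(\Delta-l\,\delta G)/\ell$. Hence $k\le\Delta/2\ell$.

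Lemma 1.4(a), with $\Theta=\ell-\delta\mu-(d-1)\delta F-1$, and (2), (3) now give
$$\max(0,\ \ell/2-g)<f-\delta\mu\,\bigl(\tfrac12-\ell/\delta G\bigr).$$
So $f>0$, that is, $d=1$. Write $n=n_0$.

Suppose that $\mu$ is not constant. Then $\delta F\le\delta\mu<\ell$, the last inequality by Lemma 1.4(b). The displayed inequality yields
$$\frac{\ell}{\delta G}>\frac12-\frac1n\ge\frac2m\qquad\text{and}\qquad\frac g\ell+\frac\ell{\delta G}>1-\frac1n .$$
But for $\ell/\delta G\in[2/m,1/2]$, the last sum is at most $1/2+2/m\le1-1/n$. ∎

### Minimal charts

**Corollary 4.7.** *A ruling of minimal degree of the pencil $F$ forms an admissible chart with $F$.*

*Proof.* If $d\ge2$, then $f=0$. So $\delta G>0$ by Lemma 4.2, and $\gamma=1/m\le1/5$. This contradicts 4.5 and 4.6. ∎

**Corollary 4.8.** *Let $(F,G,R)$ be an admissible chart with $\delta F,\delta G>0$, in which each of $F,G$ is a ruling of minimal degree of the pencil of the other. Suppose that $\delta R$ is minimal in $R+\mathbb C[F,G]$. Then*
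$$\max(\delta F,\delta G)\ge\tfrac74\delta R,\qquad\text{and}\qquad\delta G\ge\tfrac75\delta R\ \text{ or }\ \delta F\ge2\delta R .$$

*Proof.* Apply 4.5 to the pencil of the function of smaller degree. Let $t\le1$ be the ratio of the two degrees. Since $m\geq14$ and $n\geq5$, we have $\gamma\le1/5+t/14\le19/70$. In particular, $\gamma>1/4$ forces $t>7/10$.

If $x\le1/2$, then $\mu$ is constant by 4.6. Otherwise $x(2-x)<57/70$ gives $x<4/7<t$, and $\mu$ is constant because $\delta\mu<\delta y$. In both cases
$$\delta R\le\delta y\leq\tfrac47\max(\delta F,\delta G).$$

Finally, suppose that $\delta G<\frac75\delta R$, so that $\delta F>\delta G$ and $t<\frac75x$. If $x>1/2$, then $x(2-x)<\frac35+\frac3{10}x$, which fails on $(1/2,1)$. Hence $\delta F\ge2\delta R$. ∎

## 5. Additive group actions on $X$

**Theorem 5.1.** *Every locally nilpotent derivation of $B$ kills one of the functions $F,G$ of some admissible chart.*

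**5.2.** Suppose that $E$ is a counterexample. Choose an admissible chart with $\delta F+\delta G$ minimal. By 4.7, the hypothesis of 4.8 on the rulings holds, and
$$\delta G^*\ge\delta G,\qquad\delta F^*\ge\delta F .$$
Adding to $R$ a polynomial in $F,G$ without constant term, we may assume that $\delta R$ is minimal. We rescale $\delta$ so that $\delta R=1$; of $\delta\omega$ we retain only that it is positive. Put
$$s=\delta G,\qquad f=\delta F/n,\qquad g=s/m,\qquad g^*=\delta G^*/m,$$
and let $w$ be the weighted degree with weights $\delta F,s,1$.

From now on, $a$ and $b$ are the actual degrees of $R$ on $Z_P$ and $Z_Q$. Each is either *reduced*, that is, equal to its value in Lemma 3.3, or a positive multiple of $m$, respectively $n$. Since these curves have one place at infinity,
$$w(P)=\max(m,a\,\delta F),\qquad w(Q)=\max(n,bs).$$

Let $\varepsilon=\delta(dF\wedge dR)-\delta F$, so that $\delta\omega\le\varepsilon\le1$. Let $e$ be the least exponent such that $\bar R^e$ is a monomial in $\bar F$, with $e=\infty$ if there is none. By the choice of $R$, we have $e\ge2$. Put
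$$\theta=1-\frac{1-\varepsilon}{e}\ge\frac{1+\varepsilon}2 .$$
By Lemma 1.4(a), $\delta h\ge\theta\,w(h)$ for all $h\in\mathbb C[F,R]$.

We say that there is a *tie* if $\delta P<w(P)$. In that case $a\,\delta F=m$, the degree $a$ is reduced, and $e\ge m/a$.

### The basic inequalities

**5.3.** Take a nonconstant $\xi\in\ker E$. Let $i\ge0$ be minimal such that $\beta=F^i\xi$ lies in $V_P$. Write
$$\beta=\sum_{j=-j_0}^{j_1}\beta_j(F,R)\,G^j,$$
with $j_0,j_1\ge0$ minimal. Then $P^{-j}$ divides $\beta_j$ for $j<0$, and $\beta\in(F,Q)^i$. Put $D=\max_j(\delta\beta_j+js)$. We claim that
$$j_0\,\delta G^*\le D,\qquad j_1s\le D,\qquad ib\le j_0+j_1,\qquad ni\min(\theta,g^*)\le D.\tag{4}$$
The first two are clear. If $i>0$, then $\beta|_{F=0}$ is a nonzero multiple of $Q^i$, which gives the third. Moreover some $\beta_j(0,R)$ then has degree at least $ni$. For $j<0$, the factor $P^{-j}$ accounts for $m|j|$ of this degree and contributes $|j|\,\delta G^*$ to $D$. Each remaining unit contributes at least $\theta$. This gives the fourth.

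Lemma 1.4(a), applied to the variable $G$ over $\mathbb C(F,R)$, gives
$$i\,\delta F=\delta\beta\ge D-(\varepsilon-\delta\omega)(j_0+j_1).\tag{5}$$
We have $j_0+j_1>0$, for otherwise $\xi\in\mathbb C[F,R]$ and $\delta\xi\geq\theta w(\xi)>0$. With $h=1/s+1/\delta G^*$, we conclude that
$$\min\left(\frac{h\,\delta F}{b},\ \frac f{\min(\theta,g^*)}\right)+\varepsilon h>1.\tag{6}$$

The same inequality holds with $F$ and $G$ exchanged; we need only a consequence of it. Let $1-t$ be the analogue of $\varepsilon$. A tie for $Q$ has exponent at least $n/b\ge5$, so $\delta Q\ge(1-t/5)w(Q)$. Put
$$M=\max(\delta F,\ w(Q)-\delta F),\qquad\zeta=g/\min(1,M/n).$$
Then $\delta F^*\ge(1-t/2)M$, and the analogue of (6) gives $(1+t)\zeta+(1-t)/\delta F+1/M>1$. Hence
$$\zeta+1/M+\max(\zeta,\ 1/\delta F)>1.\tag{7}$$

The inequalities (4) also hold when $\delta$ is replaced by any weighted degree in $F,G,R$ with $w(R)=1$ and $w(G^*)>0$. In that case $\theta=1$ and $D=w(\beta)$.

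**Lemma 5.4.** *Consider positive weights with $w(R)=1$, $f\le1/2$ and $7/5\le s\le5$, and suppose that $b$ is reduced. Then $i\,w(F)+j_0+j_1\le w(\beta)$. If $g\ge1/5$, then moreover $f/\min(1,g^*)+h\le1$ and $h\le1/2$.*

*Proof.* Let $g\ge1/5$. Then $h\le5/14+1/9<1/2$. If $m=14$, we have $g^*\ge\max(1,5f/2)-g$, so the sum is at most $(2/5+1/14g)/(1-g)$. This is less than $1$ on $[1/5,5/14]$. If $m\ge21$, the sum is at most $21/32+5/21+1/16<1$. The first claim then follows from (4).

Let $g\le1/5$, and put $\Lambda_0=i\,w(F)/D\le f/(1-g)\le5/8$. We claim that
$$j_1s\le D-i\min\bigl(w(F),\ n-bs\bigr).$$
This is clear if $j_1=0$, or if the order $l$ of $\beta_{j_1}$ along $F=0$ is at least $i$. Otherwise the coefficient of $F^l$ in $\beta$ has degree $j_1$ in $G$ and is divisible by $Q^{i-l}$. So $D\ge l\,w(F)+(i-l)(n-bs)+j_1s$, which proves the claim.

Now $n-bs\ge w(F)(2-2s/5)$ and $w(G^*)\ge56/5$. Therefore
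$$\frac{i\,w(F)+j_0+j_1}{D}\le\Lambda_0\Bigl(1-\frac{\min(1,\,2-2s/5)}s\Bigr)+\frac1s+\frac5{56}.$$
The right side increases with $\Lambda_0$. At $\Lambda_0=5/8$ it is at most $55/56$. ∎

### Proof of Theorem 5.1

We obtain a contradiction in each of seven cases.

**Case 1: $s<7/5$.** By 4.8, $\delta F\ge2$. We have $g\le1/10$ and $M\ge n/2$, so $\zeta\le1/5$. Then (7) fails if $\zeta\ge1/\delta F$, if $n\ge9$, or if $\delta F\ge5/2$. For $n=5$ and $2\le\delta F\le5/2$, its left side is at most $\frac{3}{2(5-\delta F)}+\frac1{\delta F}\le1$.

**Case 2: $b$ is not reduced and $7/5\le s\le5$.** Here $w(Q)\ge ns$, so $M\ge ns/2$ and $\zeta\le\max(s/14,1/7)$.

Suppose that $\delta F\ge7/4$. If $\zeta\ge1/\delta F$, the left side of (7) is at most $5/7+2/7$. Otherwise it is at most $\max(s/14,1/7)+4/7+1/(5s-7/4)<1$.

Suppose that $\delta F<7/4$. Then $s\ge7/4$ by 4.8. Moreover $\delta F/b\le7/20$ and $\delta G^*\ge\delta P/2\ge\frac72(1+\varepsilon)$. The left side of (6) is at most $(7/20+\varepsilon)h\le27/35+27/140<1$.

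**Case 3: no tie, and $s\ge5$.** Put $v=s/w(P)\le1/2$. Then $h=1/s(1-v)$. Moreover $s\ge14v$ and $\delta F/bs\le1/7v$.

If $v\ge2/7$, the left side of (6) is at most
$$\frac{1/7v+\min(1/5,\ 1/14v)}{1-v}.$$
This is convex on either side of $5/14$, and less than $1$ at $v=2/7$, $5/14$ and $1/2$.

If $v\le2/7$, then $h\le7/25$ and $g^*\ge5/7$. Since $2\delta F\le\max(n,bs)$, the minimum in (6) is at most $\max(1/(1+\varepsilon),\,7/10)$. So (6) fails.

**Case 4: no tie, $b$ is reduced, and $7/5\le s\le5$.** Here $w(Q)=n$, so $f\le1/2$.

If $g\ge1/5$, the left side of (6) is at most $\max\bigl(1/(1+\varepsilon),\ f/\min(1,g^*)\bigr)+\varepsilon h$. This is at most $1$ by Lemma 5.4.

Let $g\le1/5$. Since $\delta P=w(P)$, Lemma 1.4(a) gives $D\ge\theta\,w(\beta)$. So (5) gives
$$i\,\delta F\ge w(\beta)-(1-\varepsilon)\frac{w(\beta)}e-(\varepsilon-\delta\omega)(j_0+j_1).$$
By Lemma 5.4, $j_0+j_1\le w(\beta)-i\,\delta F$. The same bound holds for $w(\beta)/e$. Indeed, $i\,\delta F\le\frac58w(\beta)$ in general, and if $e=2$, then $\delta F\le2$, so that $i\,\delta F\le\frac12w(\beta)$. As $\delta\omega>0$, this is a contradiction.

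In the remaining cases there is a tie. Then $f=m/an$ and $g^*\ge\max(g,\theta-g)$.

**Case 5: a tie, with $f>1/2$.** By Lemma 3.3, $m\ge3a\ge21$, so $\theta\ge(2+\varepsilon)/3$. Since $2\delta F>n$, we have $bs\ge2\delta F$, that is, $1/ab\le g/2$. By Case 2 and $n\geq5b$, we may assume that $s\ge5$. The left side of (6) is at most
$$\Bigl(\frac1{ab}+\frac\varepsilon m\Bigr)\Bigl(\frac1g+\frac1{g^*}\Bigr)\le\Bigl(\frac12+\frac\varepsilon5\Bigr)\frac{\theta}{\theta-2/7}.$$
For $g\le2/7$ this uses $1/ab\le g/2$ and $1/m\le g/5$. For $g\ge2/7$ it uses $ab\ge7$ and $m\ge21$. The right side is at most $1$, because $\frac{2+\varepsilon}3\bigl(\frac12-\frac\varepsilon5\bigr)\ge\frac3{10}>\frac27$ on $[0,1]$.

**Case 6: a tie, with $f\le1/2$ and a noninitial pair.** By Lemma 3.3, there are two possibilities:

- $m\ge21$, $e\ge3$, $\delta F\ge3$ and $f\le2/7$;
- $m=14$, $e=2$, $\delta F=2$ and $f\le2/9$.

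If $g\le4/15$, the left side of (7) is at most $\frac{56}{75}+\frac2{15}$, respectively $\frac{12}{35}+\frac17+\frac12$. Both are less than $1$.

If $g\ge4/15$, the left side of (6) is at most $2f/\theta+15\varepsilon/2m$, which is convex in $\varepsilon$. Its values at $\varepsilon=0,1$ are at most $6/7,\ 13/14$, respectively $8/9,\ 247/252$.

**Case 7: a tie, with the initial pair.** Here $\delta F=2$ and $\delta G^*\ge\max(s,\,7+7\varepsilon-s)$.

If $s\ge5$, the left side of (6) is at most $(2+\varepsilon)h$. For $\varepsilon\le1/2$ we have $h\le2/5$, and for $\varepsilon\ge1/2$ we have $h\le1/5+1/(2+7\varepsilon)$. So (6) fails.

By Cases 1 and 2, we may now assume that $7/5\le s\le5$ and $b=1$. After scaling, $P$ and $Q$ are those of Theorem 0.2, and $\varphi=\delta\Phi<2$. Since $dF\wedge dR=-d\Phi\wedge dR$, we have $\varphi-1\ge\varepsilon>0$. Put
$$t=2-\varphi,\qquad s_0=\min\bigl(5,\ s/(1-t)\bigr).$$
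Let $w_0$ be the degree with weights $(2,s_0,1)$ on $(F,G,R)$. Let $w_1$ be the degree with weights $(\varphi,s,1)$ on $(\Phi,G,R)$. Put $d_0=w_0(\xi)$. By (4) and Lemma 5.4, applied to $w_0$, we have $d_0>0$ and
$$2i\le\tfrac{28}{17}d_0,\qquad j_0+j_1\le d_0,\qquad\deg_F\beta_j\le\tfrac{35}{17}d_0 .\tag{8}$$

**Lemma 5.5.** $w_1(\xi)\ge(1-t)d_0$.

*Proof.* It suffices to treat the $w_0$-top form $\xi_0$ of $\xi$, because $\Phi$, $F$, $G$ and $R$ are $w_0$-homogeneous.

Grade $V_Q=\mathbb C[R,F,F^*]$ by $(1,2,3)$, so that $G$ has degree $5$. Let $p\in\mathbb P(1,2,3)$ be the point $R=1$, $\Phi=G=0$. There $\Phi$ and $G$ are local coordinates. For a homogeneous $H$ prime to $G$, Bézout's theorem bounds the local intersection number:
$$\iota(H):=(H\cdot G)_p\le\tfrac56\deg H .$$

Suppose first that $s_0<5$. The monomials $G^jF^lR^{l'}$ and $G^j(F^*)^lR^{l'}$ form a basis of $V_Q[1/G]$, and their top forms are linearly independent. So $\xi_0=\sum c_jG^j$, with homogeneous $c_j\in\mathbb C[F,R,R^5/F]$. By the bound above, $c_j$ has order at most $\deg c_j$ along $\Phi=0$. Hence $w_1(c_jG^j)\ge(1-t)(\deg c_j+js_0)=(1-t)d_0$.

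Suppose now that $s_0=5$. Then $\xi_0=H/G^j$, with $j\in\mathbb Z$ and $H\in V_Q$ homogeneous and prime to $G$. Since the top form of $P$ is $\Phi^7$, we have $\iota(H)\ge7j$.

Let $\nu$ be the monomial valuation at $p$ with $\nu(\Phi)=1$ and $\nu(G)=\gamma:=(5-s)/t\in[0,5]$. Then $w_1(\xi_0)=d_0-t(\nu(H)-\gamma j)$. So it suffices to show that
$$\nu(H)+\tfrac{5-\gamma}7\,\iota(H)\le\deg H,$$
and we may assume that $H$ is irreducible. By the bound on $\iota$, this holds if $\nu(H)/\deg H\le(17+5\gamma)/42$. For $\gamma\ge18/5$, that follows from $\nu(H)\le\iota(H)$.

For smaller $\gamma$, consider the irreducible elements of $V_Q$
$$Y_1=\Phi,\qquad Y_2=(R\Phi^2-G)/F,\qquad Y_3=(\Phi^3-RG)/F .$$
The curve $Y_l$ has degree $l+1$, and $\iota(Y_l)=l$. Take $l=1,2,3$ according as $\gamma$ lies in $[0,1]$, $[1,3]$ or $[3,18/5]$. For $H=Y_l$ the required inequality is immediate. Otherwise Bézout's theorem gives
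$$\frac{\nu(H)}{\deg H}\le\frac{l+1}{6}\max\Bigl(1,\frac\gamma l\Bigr)\le\frac{17+5\gamma}{42}.\qquad∎$$

We return to Case 7. Choose $j$ attaining $w_1(\beta)$. Let $k$ be the order of vanishing of the $w_1$-top form of $\beta_j$ at $(\bar\Phi,\bar R)$. By Lemma 1.4(a) and (5),
$$0=\delta\xi\ge w_1(\xi)-(\varphi-1-\varepsilon)k-(\varepsilon-\delta\omega)(j_0+j_1).$$
By (8) and Lemma 5.5, $(\varphi-1)(j_0+j_1)\le w_1(\xi)$. So we reach a contradiction once we know that $(\varphi-1)k\le w_1(\xi)$.

If $k>0$, it is the multiplicity of a binomial $\Phi^q-cR^{q\varphi}$, and $q\ge2$ because $1<\varphi<2$. If $q\ge3$, then $k\le\deg_F\beta_j/3\le d_0$, which suffices. If $q=2$, then $\varphi=3/2$, and the top form $\Phi^7$ of $P$ is prime to the binomial. Therefore
$$k\le\tfrac13w_1(\beta)=\tfrac13\bigl(w_1(\xi)+2i\bigr)\le\tfrac{73}{51}w_1(\xi),$$
which suffices as well. This proves Theorem 5.1. ∎

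### Proof of the main results

A general fiber of a function occurring in an admissible chart is a Danielewski surface whose polynomial has $m$ or $n$ simple roots. So Theorem 0.3 follows from Theorem 5.1 and Lemma 3.3.

Suppose that $X\simeq\mathbb A^3$. A partial derivative then kills such a function, whose general fiber is therefore the product of an irreducible affine curve with $\mathbb A^1$. This fiber has Euler characteristic at most $1$, whereas the Danielewski surface has Euler characteristic at least $5$. So $X\not\simeq\mathbb A^3$. Together with Propositions 2.3, 2.4 and 2.5, this proves Theorem 0.2. ∎
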